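\documentclass[10pt]{article}

\usepackage{amssymb,amsmath,amsthm,paralist,a4}
\usepackage[T1]{fontenc}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sha}{\mathrm{Sh}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\sep}{\mathrm{sep}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

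\title{\bf On local solubility over higher dimensional function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\em Abstract:} Over a function field of dimension at least two, the existence of local points on a variety can be tested at the divisorial valuations, at all valuations, or at the points of a model. We prove that the divisorial valuations suffice, for arbitrary varieties. This holds in every dimension in residue characteristic zero, and up to dimension three if the residue characteristic is large compared with the size of the equations. As an application, we obtain Hasse principles over semi-global fields.
\end{quote}

\bigskip

\section{Introduction}

Let $F$ be the function field of an integral, separated, noetherian and excellent scheme $S$, and let $Z$ be an $F$-scheme of finite type. If $S$ is normal of dimension one, then the nontrivial valuations of $F$ with a center on $S$ correspond to the closed points of $S$. One calls $Z$ {\em locally soluble} if it has a point over each of the associated completions.

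\smallskip
In higher dimensions most valuations are not discrete, and the term has more than one meaning. By a {\em model} we mean an integral scheme which is proper and birational over $S$. A valuation of $F$ is {\em divisorial} if its valuation ring is the local ring of a point of codimension one on a normal model. We write $F_w$ for the completion at a discrete valuation $w$, and $F_v^h$ for the henselization at an arbitrary valuation $v$. Let $T\subsetneq S$ be a closed subset. We consider the following conditions on $Z$:

\medskip
\begin{compactdesc}
\item[divisorial solubility:] $Z(F_w)\neq\varnothing$ for every divisorial valuation $w$.
\item[valuative solubility:] $Z(F_v^h)\neq\varnothing$ for every nontrivial valuation $v$ of $F$ with a center on $S$.
\item[solubility on a model along $T$:] there is a normal model $S'$ such that $Z$ has a point over the fraction field of the henselian local ring $\O^h_{S',x}$ for every $x\in S'$ above $T$.
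\end{compactdesc}

\medskip\noindent
The second condition clearly implies the first, and a compactness argument shows that it implies the third. The problem is whether the first condition implies the other two.

\smallskip
This problem has been studied mainly for {\em semi-global fields}, i.e.\ function fields of curves over complete discretely valued fields. For these, the patching method of Harbater, Hartmann and Krashen \cite{HHK1} produces rational points from local points on a model, whereas the Hasse principles conjectured by Colliot-Th\'el\`ene, Parimala and Suresh \cite{CPS} refer to discrete valuations. The two kinds of hypotheses were compared for torsors under special classes of groups in \cite{CPS} and \cite[\S 8]{HHK2}. Harbater, Hartmann,Karemaker and Pop \cite{HHKP} showed for arbitrary varieties that solubility at all valuations amounts to solubility on a model. Mehmeti \cite{Me} passed from discrete valuations to all valuations of rank one under smoothness assumptions on models of $Z$. Gille and Parimala \cite{GP1,GP2} treated twisted flag varieties and torsors under reductive groups, with explicit restrictions on the residue characteristic. To our knowledge, the passage from divisorial valuations to all valuations was open for general varieties, already in residue characteristic zero.

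\smallskip
Our results need no group action and no assumption on the reduction of $Z$. We say that $Z$ has {\em complexity at most $d$} if it is covered by open subschemes, each of which can be defined in $\A^d_F$ by $d$ equations of degree at most $d$. Nothing is required of the coefficients.

\begin{theorem}[see Theorems~\ref{main} and \ref{model}]\label{intro1}
For every $d$ there is an integer $N(d)$ with the following property. Let $Z$ be divisorially soluble and of complexity at most $d$. Suppose that one of the following holds:

\smallskip
\begin{compactitem}
\item[\rm (i)] $S$ is a $\Q$-scheme.
\item[\rm (ii)] $\dim S\le 3$, and every residue characteristic of $S$ is zero or larger than $N(d)$.
\end{compactitem}

\smallskip\noindent
Then $Z$ is valuatively soluble, and soluble on a model along every closed subset $T\subsetneq S$.
\end{theorem}

This solves the problem in residue characteristic zero. We do not solve it in small residue characteristic $p$. There we prove only that $Z$ acquires a point over a purely wild extension of $F_v^h$ if $\dim S\le3$. For schemes $S$ of any dimension which are of finite type over a field or over $\Z$, we obtain a zero-cycle of $p$-power degree over $F_v^h$. The bound $N(d)$ is independent of $S$, but our proof does not make it explicit. For $p>0$ our results therefore do not subsume the explicit ones quoted above.

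\smallskip
Now let $F$ be semi-global. For a point $P$ of the closed fibre of a regular projective model $\X$ over the ring of integers of the base field, let $F_P$ be the fraction field of $\hat\O_{\X,P}$.

\begin{theorem}[see Theorem~\ref{semiglobal} and Corollary~\ref{hasse}]\label{intro2}
Let $Z$ be a scheme of complexity at most $d$ over a semi-global field $F$ whose residue characteristic is zero or larger than $N(d)$. Then $Z$ has points over the completions of $F$ at all discrete valuations if and only if, for some regular projective model, it has points over all the fields $F_P$.

If, moreover, $Z$ is a variety on which a connected rational linear algebraic group acts, transitively on $Z(E)$ for every field extension $E|F$, then these conditions imply $Z(F)\neq\varnothing$.
\end{theorem}

For the proof, we refine divisorial valuations along regular flags and use the resulting valuations to approximate a given valuation $v$. An ultraproduct of the completions is then a valued extension of $F_v^h$ over which $Z$ has a point. Its value group and residue field are close enough to those of $v$ for the Ax--Kochen--Ershov principle to descend this point. Valuations attached to flags were used by Kerz and Schmidt \cite[\S4]{KS} to pass from divisors to arbitrary valuations in the study of tame ramification; see also \cite{HT}. The use of existential closedness in the approximation of places goes back to Kuhlmann and Prestel \cite{KP}. Related transfer arguments occur in the work on Colliot-Th\'el\`ene's conjecture on surjectivity on $p$-adic points \cite{De,LSS,Po}, where the hypothesis is the splitness of fibres instead of the existence of points.

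\section{Some model theory of valued fields}

For a valued field $(K,v)$, the valuation ring, its maximal ideal, the value group and the residue field are denoted by $\O_v$, $\m_v$, $vK$ and $Kv$. We write $A\prec_\exists B$ if the structure $A$ is existentially closed in the extension $B$. For fields this means that every finite system of polynomial equations and inequations over $A$ which is solvable in $B$ is solvable in $A$. For ordered abelian groups, one uses linear equations and strict inequalities with integer coefficients and constant terms in $A$. Equivalently, $B$ embeds over $A$ into an ultrapower of $A$.

The first lemma belongs to the theory of regular ordered groups \cite{RZ}. We include a direct proof.

\begin{lemma}\label{groups}
Let $\Gamma\subset\Delta$ be ordered abelian groups such that $\Gamma$ is nonzero and archimedean and $\Delta/\Gamma$ is torsion-free. If\/ $\Gamma\cong\Z$, assume in addition that the positive generator of\/ $\Gamma$ is the least positive element of $\Delta$. Then $\Gamma\prec_\exists\Delta$.
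\end{lemma}

\begin{proof}
We may assume that $\Delta/\Gamma$ is finitely generated, so that $\Delta=\Gamma\oplus\Z\varepsilon_1\oplus\dots\oplus\Z\varepsilon_m$ as a group. Every retraction $\Delta\to\Gamma$ preserves equations. It is therefore enough to find a retraction which keeps finitely many given positive elements positive. In other words, we have to solve in $\Gamma$ a finite system
\[
\gamma_k+\sum_j n_{kj}x_j>0\qquad(\gamma_k\in\Gamma,\ n_{kj}\in\Z) \leqno(*)
\]
which is satisfied by $x_j=\varepsilon_j$. By Fourier--Motzkin elimination, a system of this shape is solvable in every nonzero ordered $\Q$-vector space containing the ordered group generated by its constant terms as soon as it is solvable in one of them.

Embed $\Gamma$ into $\R$. The set of real solutions of $(*)$ is then nonempty and open. If $\Gamma$ is dense in $\R$, this set meets $\Gamma^m$.

Otherwise $\Gamma\cong\Z$, and the additional assumption says that $\Gamma$ is convex in $\Delta$. We discard the inequalities in which all $n_{kj}$ vanish. For the others, the class of $\sum_j n_{kj}\varepsilon_j$ in the ordered group $\Delta/\Gamma$ is nonzero, hence positive. So the homogeneous system $\sum_j n_{kj}x_j>0$ has a solution in $\Q^m$. A sufficiently large and divisible multiple of it solves $(*)$ in $\Z^m$.
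\end{proof}

\begin{definition}
A valued field $(K,v)$ is a {\em tame field} if it is henselian and perfect and the ramification group of $K^\sep|K$ is trivial. An algebraic extension $K'|K$ of henselian fields of residue characteristic $p>0$ is {\em purely wild} if $vK'/vK$ is a $p$-torsion group and $K'v|Kv$ is purely inseparable.
\end{definition}

Henselian fields of residue characteristic zero are tame. In residue characteristic $p>0$, a finite purely wild extension has $p$-power degree, and every henselian field has a purely wild extension which is a tame field \cite{KPR}. A tame field then has $p$-divisible value group and perfect residue field. If $(K,v)$ is henselian, or tame, then so is $(K,v_1)$ for every coarsening $v_1$ of $v$. For tameness this holds because $\m_{v_1}\subset\m_v$, so that the ramification group of $v_1$ is contained in that of $v$.

We need the following form of the Ax--Kochen--Ershov principle. See \cite[Appendix]{KP} for residue characteristic zero and \cite[Theorem~1.4]{Ku} for the general case.

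\begin{theorem}\label{AKE}
Let $(L|K,v)$ be an extension of valued fields with $K$ tame. If $vK\prec_\exists vL$ and $Kv\prec_\exists Lv$, then $K\prec_\exists L$.
\end{theorem}

\begin{remark}
It makes no difference whether $L$ is required to be tame as well. Henselizing $L$ changes neither $vL$ nor $Lv$. Passing further to a tame, purely wild extension replaces them by their $p$-divisible and perfect hulls. These still embed into ultrapowers of $vK$ and $Kv$.
\end{remark}

\begin{proposition}\label{largep}
For every $d$ there is an integer $N(d)$ with the following property. Let $(L|K,v)$ be an extension of valued fields with $vK\prec_\exists vL$ and $Kv\prec_\exists Lv$. Assume that $K$ is henselian, of residue characteristic zero or larger than $N(d)$. Then every $K$-scheme of complexity at most $d$ which has an $L$-point has a $K$-point.
\end{proposition}

\begin{proof}
Residue characteristic zero is covered by Theorem~\ref{AKE}. Suppose that no bound exists. Then for every $n$ we find an extension $L_n|K_n$ as in the statement, of residue characteristic $p_n>n$, and a system of $d$ equations of degree at most $d$ in $d$ variables over $K_n$ which is solvable in $L_n$ but not in $K_n$.

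Let $L|K$ be the ultraproduct of these extensions with respect to a nonprincipal ultrafilter. The field $K$ is henselian of residue characteristic zero. \L o\'s's theorem, applied to one existential formula at a time, gives $vK\prec_\exists vL$ and $Kv\prec_\exists Lv$. As the given systems have bounded size, they define a system over $K$ which is solvable in $L$ but not in $K$. This contradicts Theorem~\ref{AKE}.
\end{proof}

We fix such integers $N(d)$ for the rest of the paper.

\section{The Key Lemma}

Let $S$ and $F$ be as in the introduction. We begin with a standard fact on prime divisors.

\begin{lemma}\label{divisor}
Let $E|F$ be a finite extension. Let $w'$ be a discrete valuation of $E$ whose valuation ring is essentially of finite type over $S$. Then the restriction $w$ of $w'$ to $F$ is divisorial.
\end{lemma}

\begin{proof}
Let $x\in S$ be the center of $w$ and put $n=\dim\O_{S,x}$. As $S$ is universally catenary, the dimension formula gives $\trdeg(Ew'|k(x))=n-1$. The extension $Ew'|Fw$ is finite, so there are $f_1,\dots,f_{n-1}\in\O_w$ whose residues are algebraically independent over $k(x)$. Let $S'$ be the normalized closure of the graph of $(f_1,\dots,f_{n-1})$ in $(\mathbb P^1_S)^{n-1}$, and let $x'$ be the center of $w$ on $S'$. Then $\trdeg(k(x')|k(x))=n-1$, and the dimension formula gives $\dim\O_{S',x'}=1$. Hence $\O_w=\O_{S',x'}$.
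\end{proof}

Let $K|F$ be an algebraic extension, possibly infinite, and let $v$ be a valuation of $K$ with a center on $S$.

\begin{definition}
Let $\Sigma\subset K^\times$ be a finite set. A {\em chart for $\Sigma$} is a regular local ring $A\subset K$, essentially of finite type over $S$ and dominated by $\O_v$, together with a regular system of parameters $t_1,\dots,t_c$, such that

\smallskip
\begin{compactitem}
\item[\rm (1)] $\Sigma\cap\O_v\subset A$, and
\item[\rm (2)] every $f\in\Sigma$ has the form $u\,t_1^{a_1}\cdots t_c^{a_c}$ with $u\in A^\times$ and $a_j\in\Z$.
\end{compactitem}

\smallskip\noindent
We say that $(K,v)$ {\em has enough charts} if every finite subset of $K^\times$ has a chart.
\end{definition}

The fraction field of a chart is a finite extension of $F$.

\begin{proposition}\label{charts}
Let $p\ge0$ be the residue characteristic of $v$. Then $(K,v)$ has enough charts in each of the following cases:

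\smallskip
\begin{compactitem}
\item[\rm (a)] $p=0$.
\item[\rm (b)] $\dim S\le3$.
\item[\rm (c)] $S$ is of finite type over an excellent scheme of dimension at most $3$, and there is a prime number $\ell\ne p$ such that every finite extension of $K$ has $\ell$-power degree.
\end{compactitem}
\end{proposition}

\begin{proof}
Let $\Spec(R)\subset S$ be an affine neighbourhood of the center of $v$, and let $R'$ arise from $R$ by inverting all prime numbers different from $p$. Given $\Sigma$, put $E=F(\Sigma)$ and let $B$ be the integral closure of $R'[\Sigma\cap\O_v]$ in $E$. Then $B\subset\O_v$ is of finite type over $R'$ and has fraction field $E$, and $\dim B\le\dim S$. Write the elements of $\Sigma$ as quotients of elements of $B$, and let $g$ be the product of all numerators and denominators.

In cases (a) and (b) there is a proper birational morphism $Y\to\Spec(B)$ with $Y$ regular, such that the zero set of $g$ on $Y$ is a strict normal crossing divisor. In case (a), $B$ is an excellent $\Q$-algebra and we use \cite{Hi,Te1}. In case (b) we use resolution of excellent threefolds \cite[Theorem~1.1]{CP}, followed by embedded resolution of excellent surfaces \cite{CJS}. The local ring of $Y$ at the center of $v$ is a chart for $\Sigma$.

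In case (c) we may assume $p>0$. By Temkin's refinement of Gabber's alteration theorem \cite[Theorem~1.2.5]{Te2}, there is a projective alteration $Y\to\Spec(B)$ of $p$-power degree with $Y$ regular and with the same property of $g$. Let $E'$ be the function field of $Y$. The dimension of the $K$-algebra $E'\otimes_EK$ is prime to $\ell$, so one of its residue fields is $K$. This embeds $E'$ into $K$ over $E$, and we take the local ring of $Y$ at the center of $v|_{E'}$.
\end{proof}

\begin{lemma}[Key Lemma]\label{key}
Let $K|F$ be an algebraic extension and let $v$ be a valuation of rank one on $K$ with a center on $S$. Assume that $(K,v)$ has enough charts. Then there is an extension of valued fields $(L|K,v)$ with the following properties:

\smallskip
\begin{compactitem}
\item[\rm (i)] Every divisorially soluble $F$-scheme of finite type has an $L$-point.
\item[\rm (ii)] $Kv\prec_\exists Lv$.
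\item[\rm (iii)] $vK\prec_\exists vL$.
\end{compactitem}
\end{lemma}

\begin{proof}
{\em First step: flags.} Let $I$ be the set of finite subsets of $K^\times$. If $vK\cong\Z$, we fix a uniformizer $\pi$ of $K$ and admit only the subsets which contain $\pi$.

For each $i\in I$ choose a chart $A_i$, with fraction field $E_i$, residue field $k_i$ and parameters $t_1,\dots,t_c$. The parameters and their number depend on $i$. We have $c\ge1$, since $K|E_i$ is algebraic and $v$ is therefore nontrivial on $E_i$. If $vK\cong\Z$, then $\pi=u\prod t_j^{a_j}$ with $a_j\ge0$, because $\pi\in A_i$. As $v(t_j)\ge v(\pi)$ for all $j$, the element $\pi$ is a unit times a single parameter. In this case we number the parameters so that $\pi\in A_i^\times t_c$.

For $j=1,\dots,c$, consider the $t_j$-adic valuation on the fraction field of the regular local ring $A_i/(t_1,\dots,t_{j-1})$. The composite of these valuations is a valuation
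\[
w_i:E_i^\times\longrightarrow\Z^c.
\]
Here $\Z^c$ is ordered lexicographically and $w_i(t_j)$ is the $j$-th basis vector. In particular, $w_i(t_c)$ is the least positive element. The valuation ring of $w_i$ dominates $A_i$, and its residue field is $k_i$.

Let $L_i$ be the completion of $E_i$ at the $t_1$-adic valuation. This completion still has uniformizer $t_1$ and residue field $\Frac(A_i/t_1)$. So the same composition extends $w_i$ to $L_i$, with value group $\Z^c$ and residue field $k_i$. By Lemma~\ref{divisor}, $L_i$ contains the completion of $F$ at a divisorial valuation.

\medskip\noindent
{\em Second step: the field $L$.} Choose an ultrafilter $\U$ on $I$ which contains the set $\{i\mid i\supset i_0\}$ for every $i_0\in I$. The words ``almost all'' refer to $\U$. Let $L$ be the ultraproduct of the valued fields $(L_i,w_i)$.

Every $f\in K$ lies in $E_i$ for almost all $i$. Sending $f$ to the class of the constant family defines a field embedding $K\to L$. If $f\in\O_v$, then for almost all $i$ we have $f\in A_i$, hence $w_i(f)\ge0$. If $f\in\m_v$, then for almost all $i$ it lies in the maximal ideal of $A_i$, hence $w_i(f)>0$. The valuation of $L$ therefore extends $v$, and we denote it by $v$ as well.

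A divisorially soluble scheme $Z$ has a point over every $L_i$. Cover $Z$ by finitely many affine open subschemes. One of them has an $L_i$-point for almost all $i$, and these points define an $L$-point. This proves (i).

\medskip\noindent
{\em Third step: the residue field.} Since $\O_v$ dominates $A_i$, we have $k_i\subset Kv$. We obtain embeddings
\[
Kv\longrightarrow Lv=\prod_{i}k_i\big/\U\longrightarrow (Kv)^I/\U,
\]
whose composite is the diagonal. This proves (ii).

\medskip\noindent
{\em Last step: the value group.} The group $vK$ is nonzero and archimedean. We check the remaining hypotheses of Lemma~\ref{groups}. Let $f\in K^\times$ and $n\ge1$ be such that $v(f)\in n\cdot vL$. Then $w_i(f)\in n\Z^c$ for almost all $i$, in particular for some $i$ containing $f$. For this $i$, write $f=u\prod t_j^{a_j}$ with $u\in A_i^\times$. Since $w_i(f)=(a_1,\dots,a_c)$, all $a_j$ are divisible by $n$. Hence
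\[
v(f)=n\cdot v\Big(\prod_j t_j^{a_j/n}\Big)\in n\cdot vK.
\]
As $vL$ is torsion-free, it follows that $vL/vK$ is torsion-free. If $vK\cong\Z$, then $w_i(\pi)=w_i(t_c)$ is the least positive value of $w_i$ for every $i$, so $v(\pi)$ is the least positive element of $vL$. Now Lemma~\ref{groups} gives (iii).
\end{proof}

\section{Divisorial and valuative solubility}

We can now prove the comparison theorem.

\begin{theorem}\label{main}
Let $S$ be an integral, separated, noetherian and excellent scheme with function field $F$. Let $Z$ be a divisorially soluble $F$-scheme of finite type and of complexity at most $d$. Let $v$ be a nontrivial valuation of $F$ with a center on $S$, and let $p\geq 0$ be its residue characteristic.

\smallskip
\begin{compactitem}
\item[\rm (i)] If $p=0$, then $Z(F_v^h)\ne\varnothing$.
\item[\rm (ii)] If $p>N(d)$ and $\dim S\le3$, then $Z(F_v^h)\ne\varnothing$.
\item[\rm (iii)] If $p>0$ and $\dim S\le3$, then $Z$ has a point over a finite, purely wild extension of $F_v^h$.
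\item[\rm (iv)] If $p>0$ and $S$ is of finite type over an excellent scheme of dimension at most $3$, then $Z\otimes_FF_v^h$ has a zero-cycle whose degree is a power of $p$.
\end{compactitem}
\end{theorem}

\begin{proof}
Let $K$ be an algebraic extension of $F_v^h$, equipped with the unique extension of $v$. The valuation ring of $v$ in $F$ dominates a noetherian local domain with fraction field $F$. So $v$ has finite rank \cite{Ab}, and it has a coarsening $v_1$ of rank one on $K$. The valuation $v_1$ has a center on $S$, its residue characteristic is $0$ or $p$, and $(K,v_1)$ is henselian. In each case we choose $K$ so that $(K,v_1)$ has enough charts by Proposition~\ref{charts}. The Key Lemma~\ref{key} then yields an extension $(L|K,v_1)$ with
\[
Z(L)\ne\varnothing,\qquad v_1K\prec_\exists v_1L,\qquad Kv_1\prec_\exists Lv_1.
\]

For (i) and (ii) take $K=F_v^h$. Proposition~\ref{largep} gives $Z(K)\neq\varnothing$.

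For (iii) take for $K$ a purely wild extension of $F_v^h$ which is a tame field. Then $(K,v_1)$ is tame as well, and Theorem~\ref{AKE} gives a $K$-point of $Z$. This point is defined over a finite subextension of $K|F_v^h$.

For (iv) let $\ell\ne p$ be a prime number. Take for $K$ the perfect hull of the fixed field of an $\ell$-Sylow subgroup of the absolute Galois group of $F_v^h$. All finite extensions of $K$ have $\ell$-power degree. So Proposition~\ref{charts}\,(c) applies, and $(K,v_1)$ is tame. Theorem~\ref{AKE} gives a $K$-point, hence a closed point of $Z\otimes_FF_v^h$ of degree prime to $\ell$. The greatest common divisor of the degrees of the closed points is therefore a power of $p$.
\end{proof}

\begin{remark}
We do not know whether (ii) holds for all $p$. The Key Lemma is insensitive to the characteristic, but Theorem~\ref{AKE} is false for general henselian fields: a proper immediate algebraic extension is a counterexample.
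\end{remark}

It remains to pass from valuations to a single model. For semi-global fields, this step is due to \cite{HHKP}.

\begin{theorem}\label{model}
Let $T\subsetneq S$ be a closed subset and let $Z$ be an $F$-scheme of finite type. Assume that $Z(F_v^h)\neq\varnothing$ for every valuation $v$ of $F$ whose center lies in $T$. Then there is a model $S_0$ such that
\[
Z\big(\Frac\O^h_{S',x}\big)\ne\varnothing
\]
for every normal model $S'$ dominating $S_0$ and every point $x\in S'$ above $T$.
\end{theorem}

\begin{proof}
Let $\Val_T$ be the set of valuations of $F$ with center in $T$, and let $v\in\Val_T$. The ring $\O_v$ is the filtered union of the local rings of the normal models at the centers of $v$. Henselization commutes with filtered colimits of local homomorphisms. So a given $F_v^h$-point of $Z$ is defined over $\Frac\O^h_{S_v,x_v}$ for some normal model $S_v$, where $x_v$ is the center of $v$.

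Consequently, there is an integral \'etale neighbourhood $U_v\to S_v$ of $x_v$, with trivial residue field extension, such that $Z(k(U_v))\ne\varnothing$. The section of $U_v\to S_v$ over $x_v$ extends to a dense open subscheme $W_v$ of the reduced closure of $x_v$.

The space $\Val_T$ is compact in the constructible topology. In this topology, the valuations whose center on $S_v$ lies in $W_v$ form an open neighbourhood of $v$. Finitely many of these neighbourhoods, belonging to $v_1,\dots,v_r$, cover $\Val_T$. Let $S_0$ be a model dominating $S_{v_1},\dots,S_{v_r}$.

Now let $S'$ and $x$ be as in the statement. The point $x$ is the center of some valuation in $\Val_T$, so its image in $S_{v_j}$ lies in $W_{v_j}$ for some $j$. The morphism $\Spec(\O^h_{S',x})\to S_{v_j}$ then lifts to $U_{v_j}$ on the closed point, and therefore everywhere by the henselian property. On generic points the lift gives an $F$-embedding $k(U_{v_j})\to\Frac\O^h_{S',x}$. This provides the required point of $Z$.
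\end{proof}

All valuations with center in $T$ are nontrivial. Theorem~\ref{intro1} thus follows from Theorem~\ref{main}\,(i), (ii) and Theorem~\ref{model}.

\section{Hasse principles}

Let $R$ be a complete discrete valuation ring of residue characteristic $p\ge0$, and let $F$ be the function field of a curve over $\Frac R$. We take for $S$ a normal projective $R$-curve with function field $F$. This is an excellent scheme of dimension two. Recall that $F_P=\Frac\hat\O_{\X,P}$ for a regular projective model $\X$ and a point $P$, closed or not, of its closed fibre.

\begin{theorem}\label{semiglobal}
Let $Z$ be an $F$-scheme of finite type and of complexity at most $d$. Assume that $p=0$ or $p>N(d)$. Then the following conditions are equivalent:

\smallskip
\begin{compactitem}
\item[\rm (i)] $Z$ is divisorially soluble.
\item[\rm (ii)] $Z$ is valuatively soluble.
\item[\rm (iii)] There is a regular projective model $\X$ such that $Z(F_P)\ne\varnothing$ for all points $P$ of its closed fibre.
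\item[\rm (iv)] $Z(F_w)\neq\varnothing$ for every discrete valuation $w$ of $F$.
\end{compactitem}
\end{theorem}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is part of Theorem~\ref{main}. For (ii)$\Rightarrow$(iii), apply Theorem~\ref{model} to the closed fibre $T$ of $S$. By Chow's lemma and resolution for excellent surfaces, $S_0$ is dominated by a regular projective model $\X$. We conclude since $\O^h_{\X,P}\subset\hat\O_{\X,P}$. By \cite[Proposition~7.4]{HHK2}, the completion of $F$ at any discrete valuation contains one of the fields $F_P$. This gives (iii)$\Rightarrow$(iv). Finally, (iv)$\Rightarrow$(i) is trivial.
\end{proof}

\begin{corollary}\label{hasse}
Let $G$ be a connected linear algebraic $F$-group which is rational as an $F$-variety. Let $G$ act on an $F$-variety $Z$ of complexity at most $d$ in such a way that $G(E)$ is transitive on $Z(E)$ for every field extension $E|F$. Assume that $p=0$ or $p>N(d)$. If $Z$ is divisorially soluble, then $Z(F)\neq\varnothing$.
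\end{corollary}

\begin{proof}
For such $G$ and $Z$, condition (iii) of Theorem~\ref{semiglobal} implies $Z(F)\ne\varnothing$. This is the patching theorem \cite[Theorem~3.7]{HHK1}, combined with \cite[Proposition~5.8]{HHK2}.
\end{proof}

For a smooth linear algebraic $F$-group $G$, let $\Sha_{\mathrm{div}}(F,G)\subset H^1(F,G)$ be the set of classes which are trivial over $F_w$ for all divisorial $w$. Let $\Sha_\X(F,G)$ be the set of classes which are trivial over all the fields $F_P$ of the model $\X$. In the next statement, $G$ need not be connected or reductive.

\begin{corollary}\label{sha}
For all $n$ and $D$ there is an integer $M$ with the following property. Let $G\subset\GL_n\subset\A^{n^2+1}_F$ be a smooth closed subgroup whose ideal is generated in degree at most $D$. If $p=0$ or $p>M$, then
\[
\Sha_{\mathrm{div}}(F,G)=\bigcup_\X\Sha_\X(F,G),
\]
where $\X$ runs through the regular projective models.
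\end{corollary}

\begin{proof}
By Hilbert's Theorem 90, every $G$-torsor is isomorphic to a closed subscheme $Z\subset\GL_n$ which becomes a coset $gG$ over $F^\sep$. Left translation by $g$ is linear in the matrix entries and the inverse of the determinant. So the ideal of $Z$ is generated in degree at most $D$ over $F^\sep$, and hence over $F$ by Galois descent. The complexity of $Z$ is therefore bounded by an integer $d$ depending only on $n$ and $D$. We put $M=N(d)$ and apply Theorem~\ref{semiglobal}.
\end{proof}

\appendix

\section{Example}

{\bf Example:} {\em In Theorem~\ref{main}, points over the divisorial completions cannot be replaced by points over all formal curves.}

\medskip
Let $S=\mathbb P^2_\C$ and $F=\C(a,b)$. The equation
\[
(z^2-a)(z^2-b)(z^2-ab)=0
\]
defines a finite scheme over the torus $\Spec(\C[a^{\pm1},b^{\pm1}])$. Let $Z$ be its generic fibre. At any $\C((\tau))$-point of the torus, one of $a$, $b$ and $ab$ has even order and is therefore a square. So the equation is solvable along every formal curve.

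Now let $v$ be the monomial valuation with $v(a)=1$ and $v(b)=\sqrt2$. None of the values of $a$, $b$ and $ab$ is divisible by $2$ in $vF=\Z\oplus\Z\sqrt2$. Hence $Z(F_v^h)=\varnothing$. In accordance with Theorem~\ref{main}, $Z$ is not divisorially soluble: it has no point over $\C(b)((a))$.

The example also explains why the divisorial valuations are refined along flags in the Key Lemma. An ultrapower $\Z^*$ of $\Z$ satisfies $\Z^*/2\Z^*\cong\Z/2\Z$, so it cannot contain $vF\cong\Z^2$ with torsion-free quotient.

\end{document}
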